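\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\lb}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\title{\Large\bf Bilinear stochastic averaging lemmas and global well-posedness of the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove bilinear averaging lemmas for kinetic equations with stochastic transport and use them to solve the hard-sphere Boltzmann equation in three dimensions for large data. The noise depends on time and velocity only and may be arbitrarily small. It preserves mass, momentum, energy and entropy.

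For fractional Brownian noise of index $H<1/3$, almost every realization makes the equation globally well posed for all nonnegative data with a finite fourth moment, and data that are smooth in space stay smooth. Without noise, uniqueness in the same class is false.

For Brownian noise we obtain global solutions whose collision terms are integrable, so that no renormalization is needed.
\end{abstract}

\noindent{\bf Key words.} Stochastic kinetic equations; averaging lemmas; Boltzmann equation; regularization by noise; local times.\\
{\bf AMS Class. Numbers.} 35Q20; 35R60; 60H50; 82C40

\tableofcontents

\section{Introduction}

Lions, Perthame and Souganidis \cite{LPS} showed that a noise in the transport term of a kinetic equation changes the scales of velocity averaging. The classical purpose of averaging lemmas is to solve nonlinear kinetic equations, and this leads us to
\begin{equation}\label{eq}
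\begin{cases}
\partial_t f+v\cdot\nabla_xf+\sum_j a_j(v)\,\dot B_j(t)\circ\nabla_x f=Q(f,f)\quad\text{in }(0,\infty)\times\T^3\times\R^3,\\[1mm]
f(t=0)=f^0\ge0 .
\end{cases}
\end{equation}
Here $\T^3=\R^3/\mathbb Z^3$ and $Q=Q^+-Q^-$ is the hard-sphere operator in symmetric form,
$$
Q^+(f,g)=\iint|v-v_*|f'g_*'\,d\sigma\,dv_*,\qquad Q^-(f,g)=\tfrac12\big(f\nu(g)+g\nu(f)\big),
$$
with $\nu(g)=\int|v-v_*|g_*\,dv_*$. The measure $d\sigma$ is the uniform probability on $S^2$, and primes and stars indicate evaluation at $v_*$ and at $v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$.

The $B_j$ are independent standard fractional Brownian motions in $\R^3$ of Hurst index $H$. We assume that $a=(a_j):\R^3\to\ell^2$ satisfies, for some $c_0,C_0>0$,
\begin{equation}\label{nd}
c_0|v-w|^H\le|a(v)-a(w)|\le C_0|v-w|^H .
\end{equation}
The lower bound is a non-degeneracy condition like that of \cite[Section 3]{LPS}, but with an exponent below one. An example is given by the real and imaginary parts of $\varepsilon2^{-jH}(e^{i2^jv_l}-1)$, for $j\in\mathbb Z$, $l=1,2,3$ and any $\varepsilon>0$. Examples with finitely many $a_j$ exist by Assouad's theorem \cite{As}.

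As in \cite{LPS}, the Stratonovich product is understood through the characteristics
$$
X(t,v)=tv+W(t,v),\qquad W(t,v)=\sum_ja_j(v)B_j(t),
$$
where we take the continuous version of $W$. Set $f^\sharp(t,x,v)=f(t,x+X(t,v),v)$. We write $\cT f=p$ if, for a.e.\ $(x,v)$, $f^\sharp$ is absolutely continuous in time with derivative $p^\sharp$. Let
$$
m=\jv^2=1+|v|^2,\qquad \|f\|_k=\iint\jv^k|f|\,dx\,dv .
$$
A \emph{mild solution} is a function $f\ge0$ such that $Q^\pm(f,f)^\sharp$ are locally integrable in time for a.e.\ $(x,v)$, $\cT f=Q(f,f)$, and $\|f(t)\|_2\le\|f^0\|_2$ for all $t$. It is an \emph{integrable solution} if moreover $Q^\pm(f,f)\in L^1((0,T)\times\T^3\times\R^3)$ for all $T$. The energy condition is needed for uniqueness even when $f$ does not depend on $x$ \cite{We}.

\medskip
For reference we use the deterministic case $a=0$. There, large data give renormalized solutions \cite{DL}. These are mild solutions, but the construction does not show that they are integrable. Even integrable solutions are not unique \cite{OA}. Large-data theories beyond renormalization are known for homogeneous data \cite{Ar,MW}, for delocalized collisions \cite{Po}, and in one space dimension under conditions on the kernel \cite{Bo,Ce,BCP,Wy}.

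The closest stochastic result is that of Punshon-Smith and Smith \cite{PS}, who construct renormalized martingale solutions of the Boltzmann equation with a random force. The lemmas of \cite{LPS} were developed for conservation laws in \cite{GS,ChGe}; see \cite{LPW} for Kolmogorov equations with rough signals. Noise restores uniqueness for linear transport \cite{FGP}, and a suitably chosen transport noise controls blow-up in the Navier--Stokes equations \cite{FL,Ag}. The idea that an irregular path regularizes through its occupation measure is due to \cite{CG,ChGu}.

\medskip
Can a small noise that dissipates nothing make the Boltzmann equation well posed? Our main result, Theorem \ref{th:wp}, says that it does when $H<1/3$, for all data at once and outside a single null set. The tool is an $L^1$ averaging lemma for the product of two densities, proved in Section \ref{sec:bil}. Section \ref{sec:reg} shows that smooth data do not blow up. Section \ref{sec:bm} treats Brownian noise by a different bilinear lemma, which gives integrable solutions but not uniqueness. The noise has to be rough in $v$ as well as in $t$ for the first lemma to hold (Appendix \ref{ap:det}).

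\section{Bilinear averaging, rough noise}\label{sec:bil}

The quantity to be controlled is the number of collisions,
$$
N(f,g)(t)=\int_0^t\!\!\iiint|v-v_*|\,|f(s,x,v)|\,|g(s,x,v_*)|\,dx\,dv\,dv_*\,ds .
$$
We also set $N_{k,l}(f,g)=N(\jv^kf,\jv^lg)$.

\begin{theorem}[Bilinear stochastic averaging]\label{th:bil}
Assume \eqref{nd} with $0<H<1/3$. On an event $\Omega_0$ of probability one, for all $T,\ka>0$ there is $\Lambda\ge1$ with the following property. If $\cT f=p$ and $\cT g=q$, with $f^0,g^0,p,q$ integrable, then for $t\le T$
\begin{multline}\label{bil}
N(f,g)(t)\le\ka\Big[\|f^0\|_0\|g^0\|_0+\int_0^t\big(\|p\|_0\|g\|_0+\|f\|_0\|q\|_0\big)ds\Big]\\
+\ka\Lambda\int_0^t\big(\|f\|_2\|g\|_0+\|f\|_0\|g\|_2\big)ds .
\end{multline}
\end{theorem}

Only $L^1$ norms appear on the right, and the source terms carry the arbitrarily small factor $\ka$. When $p$ is a collision operator, its norm can therefore be absorbed on the left, whatever the size of the data. Bilinear estimates for free transport are also used in the deterministic theory, see for instance \cite{Ni}, but \eqref{bil} is false without noise.

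The proof applies the damping argument of \cite{LPS} to the product of $f$ and $g$, and replaces the Fourier transform by a bound on local times. For a pair of velocities we write
$$
r=|v-v_*|,\qquad Z_t=X(t,v)-X(t,v_*)=t(v-v_*)+\gamma\beta_t,\qquad\gamma=|a(v)-a(v_*)|,
$$
where $\beta$ is a standard fractional Brownian motion in $\R^3$. For one such path, boundedness of the local time when $3H<1$ is classical \cite{GH}. We need a bound for all pairs simultaneously.

\begin{lemma}\label{lm:occ}
Almost surely, for all $T,\ka>0$ there is $\Lambda\ge1$ such that
\begin{equation}\label{occ}
r\int_I\varphi(Z_t)\,dt\le\ka\int_{\T^3}\varphi
\end{equation}
for all $v,v_*$, all Borel $\varphi\ge0$, and all intervals $I\subset[0,T]$ with $|I|\le1/\lb$, where $\lb=\Lambda(m+m_*)$.
\end{lemma}

\begin{proof}
It suffices to fix an integer $T$. Choose $\delta\in(0,1]$ such that $\mu=1-(3+\delta)H>0$. Let $\Gamma_s$ be the heat kernel of variance $s$ on $\T^3$, and let $\zeta_j=\Gamma_{4^{-j-1}}-\Gamma_{4^{-j}}$ for $j\ge0$. Since $\|\Gamma_s\|_\infty\le C(1+s^{-3/2})$ and $\|\partial_s\Gamma_s\|_\infty\le Cs^{-5/2}$,
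\begin{equation}\label{heat}
\big\||\zeta_j|*\Gamma_u\big\|_\infty\le C(1+u^{-3/2}),\qquad
\|\zeta_j*\Gamma_u\|_\infty\le\frac{C4^{-j}}{(4^{-j}+u)^{5/2}}\le C2^{-j\delta}u^{-(3+\delta)/2}.
\end{equation}
For $\pi=(v,v_*,s,t,z)$ put $L_j(\pi)=r\int_s^t\zeta_j(Z_\tau-z)\,d\tau$.

\step{One pair of velocities.} Fix $\pi$ with $\ell=r(t-s)\le1$. We may realize $\beta$ by the representation of Mandelbrot and Van Ness \cite{MvN}. Given the past up to time $\tau$, the vector $Z_{\tau'}$ is then Gaussian with covariance $u\,\mathrm{Id}$, where
$$
u=c_H\gamma^2(\tau'-\tau)^{2H}\ge c\,\big(r(\tau'-\tau)\big)^{2H}.
$$
By \eqref{heat}, the process $b_\tau=r\zeta_j(Z_\tau-z)$ satisfies, for $\tau\in[s,t]$,
$$
\E_\tau\int_\tau^t|b|\le C\int_0^\ell(1+y^{-3H})\,dy\le C\ell^\mu,\qquad
\Big|\E_\tau\int_\tau^tb\Big|\le C2^{-j\delta}\ell^\mu ,
$$
where $\E_\tau$ is the conditional expectation. Lemma \ref{lm:jn} gives
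\begin{equation}\label{tail}
\PP\big(|L_j(\pi)|>Cl\,2^{-j\delta/2}\ell^\mu\big)\le2^{-l},\qquad l=1,2,\dots
\end{equation}

\step{All pairs of velocities.} All moments of $\sup_{t\le T}|W(t,v)-W(t,w)|/|v-w|^H$ are bounded uniformly in $v\neq w$. By Kolmogorov's criterion, the $C^{H/2}$ seminorm of $v\mapsto W(\cdot,v)\in C([0,T])$ on a ball of radius $2$ has a fourth moment bounded independently of the centre. We take the $O(8^n)$ integer centres of size $O(2^n)$ and apply the Borel--Cantelli lemma. Almost surely, for $n$ large,
\begin{equation}\label{hold}
\sup_{t\le T}|X(t,v)-X(t,w)|\le2^n|v-w|^{H/2}\quad\text{if }|v|,|w|\le2^n,\ |v-w|\le1 .
\end{equation}

Let $P_n\subset\R^{11}$ be the set of $\pi$ with $|v|,|v_*|\le2^n$, $0\le s\le t\le T$, $z\in[0,1]^3$ and $r(t-s)\le2^{-n}$. Let $\eta=2^{-12(n+j)/H}$, and take a maximal $\eta$-separated subset of $P_n$. It has at most $C2^{K(n+j)}$ points, for an integer $K=K(H)$. Apply \eqref{tail} at these points with $l=(K+1)(n+j)$. The probability of a failure is at most $C2^{-n-j}$, which is summable over $n$ and $j$.

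Since $\|\zeta_j\|_{C^1}\le C2^{4j}$, the bound \eqref{hold} shows that moving $\pi\in P_n$ by at most $\eta$ changes $L_j$ by at most $C2^{2n+4j}\eta^{H/2}=C2^{-4n-2j}$. Hence, almost surely, for $n$ large and all $j\ge0$,
$$
\sup_{P_n}|L_j|\le C(n+j)2^{-\mu n-j\delta/2}.
$$
Now $\Gamma_{4^{-J}}=\Gamma_1+\sum_{j<J}\zeta_j$, so that $r\int_s^t\Gamma_{4^{-J}}(Z_\tau-z)\,d\tau\le Cn2^{-\mu n}$ on $P_n$. Letting $J\to\infty$, we find that the measure $r\int_s^t\delta_{Z_\tau}d\tau$ is at most $Cn2^{-\mu n}$ times Lebesgue measure.

Choose $n_1$ such that this bound holds, with $Cn2^{-\mu n}\le\ka$, for all $n\ge n_1$. Set $\Lambda=2^{n_1+2}$. Given $v,v_*$, let $R^2=\max(m,m_*)$ and choose $n$ with $2^{n_1}R\le2^n<2^{n_1+1}R$. If $|I|\le1/\lb$, then $r|I|\le2/(\Lambda R)\le2^{-n}$, and \eqref{occ} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bil}]
Let $\Omega_0$ be the event of Lemma \ref{lm:occ}, and take $\Lambda$ so that \eqref{occ} holds with $\ka/2$. Cutting $[s,T]$ into intervals of length $1/\lb$, we get
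\begin{equation}\label{damp}
r\int_s^Te^{-\lb(\tau-s)}\varphi(Z_\tau)\,d\tau\le\ka\int\varphi .
\end{equation}
Fix $(v,v_*)$ and set $F(\tau,x,y)=|f^\sharp(\tau,x,v)|\,|g^\sharp(\tau,y,v_*)|$. Whenever $x$ and $y$ lie outside two null sets,
$$
F(\tau)\le e^{-\lb\tau}F(0)+\int_0^\tau e^{-\lb(\tau-s)}R(s)\,ds,\qquad R=\lb F+|p^\sharp||g^\sharp|+|f^\sharp||q^\sharp| ,
$$
where the factors in $R$ are evaluated as in $F$. On the other hand,
$$
\int|f(\tau,x,v)||g(\tau,x,v_*)|\,dx=\int F(\tau,x,x+Z_\tau)\,dx .
$$
We integrate in $\tau$ and apply \eqref{damp} to $\varphi(z)=\int F(0,x,x+z)\,dx$ and to $\varphi(z)=\int R(s,x,x+z)\,dx$. This gives
$$
r\int_0^t\!\!\int|f||g_*|\,dx\,d\tau\le\ka\iint F(0)\,dx\,dy+\ka\int_0^t\!\!\iint R\,dx\,dy\,ds .
$$
Integration in $v$ and $v_*$ yields \eqref{bil}.
\end{proof}

\section{Well-posedness, global in time}\label{sec:wp}

We can now solve \eqref{eq} path by path. Let $\cM=e^{-|v|^2}$ and $\mathfrak h(f)=f\log(f/\cM)-f+\cM\ge0$, and define the entropy and its dissipation by
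$$
\mathcal H(f)=\iint\mathfrak h(f),\qquad\mathcal D(f)=\frac14\int|v-v_*|(f'f_*'-ff_*)\log\frac{f'f'_*}{ff_*}.
$$

\begin{theorem}[Stochastic Boltzmann equation]\label{th:wp}
Assume \eqref{nd} with $0<H<1/3$, and fix any realization in $\Omega_0$. For every $f^0\ge0$ with $\|f^0\|_4<\infty$, equation \eqref{eq} has exactly one global integrable solution. It conserves mass, momentum and energy, and for every $T$ the following hold.

(i) If $k\ge4$ is even and $\|f^0\|_k<\infty$, then
$$
\sup_{t\le T}\|f(t)\|_k+\int_0^T\|Q^\pm(f,f)\|_{k-2}\,dt<\infty .
$$
(ii) Two solutions satisfy
$$
\sup_{t\le T}\|f(t)-g(t)\|_2\le C\|f^0-g^0\|_2,
$$
where $C$ depends only on $T$, the realization and a bound for $\|f^0\|_4+\|g^0\|_4$.

(iii) If $\mathcal H(f^0)<\infty$, then $\mathcal H(f(t))+\int_0^t\mathcal D(f)\,ds\le\mathcal H(f^0)$.
\end{theorem}

For comparison we recall the following result, which is not used in the proofs.

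\begin{theorem}[Deterministic Boltzmann equation, \cite{OA}]
Take $a=0$. There is a datum $f^0\ge0$, with bounded velocity support and finite mass and entropy, for which \eqref{eq} has two distinct global integrable solutions.
\end{theorem}

This datum is covered by Theorem \ref{th:wp}, so an arbitrarily small noise restores uniqueness for it. The condition $\|f^0\|_4<\infty$ is that of Arkeryd's theorem for the homogeneous equation \cite{Ar}. The inequalities on weights below come from that theory, and Theorem \ref{th:bil} is what makes them usable when $f$ depends on $x$.

\begin{proof}[Proof of Theorem \ref{th:wp}]
We fix $T$ and assume $f^0\neq0$. We also allow truncations: $Q_\theta$ and $\nu_\theta$ denote the operators with kernel $\theta|v-v_*|$, where $\theta\in[0,1]$ is a function of $t$, $x$ and $m+m_*$. No constant depends on $\theta$. We use $m'+m'_*=m+m_*$ and the weak forms
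\begin{equation}\label{weak}
\int Q_\theta^+(f,g)\phi=\frac12\int\theta rfg_*(\phi'+\phi_*'),\qquad
\int Q_\theta^-(f,g)\phi=\frac12\int\theta rfg_*(\phi+\phi_*).
\end{equation}
Set
$$
[f]_k=\sup_{t\le T}\|f(t)\|_{k+2}+\int_0^T\|\cT f\|_k\,dt .
$$
Since $\cT$ commutes with weights in $v$, \eqref{bil} and \eqref{weak} give
\begin{equation}\label{crude}
N_{k,l}(f,g)(T)\le C[f]_k[g]_l,\qquad
\int_0^T\|Q^\pm_\theta(f,g)\|_k\,dt\le C_k(N_{k,0}+N_{0,k})\le C[f]_k[g]_k .
\end{equation}

\step{First step; the fourth moment.} Let $f\ge0$ satisfy $\cT f=Q_\theta(f,f)$, with $N(f,f)(T)<\infty$ and $\|f(t)\|_2\le\cE:=\|f^0\|_2$. Let $\psi_n(s)=s^2$ for $s\le n$ and $\psi_n(s)=2ns-n^2$ for $s\ge n$. Put $\Phi=\psi_n(m)$ and $w=\min(m,n)$. Because $\psi_n$ is superadditive and $\psi_n''=2\cdot\mathbf 1_{s<n}$,
$$
\Phi'+\Phi'_*-\Phi-\Phi_*\le\psi_n(m+m_*)-\psi_n(m)-\psi_n(m_*)\le2ww_* .
$$
The function $\Phi-2nm$ is bounded, so it can be used in \eqref{weak}. Adding $2n$ times the energy inequality, we obtain
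\begin{equation}\label{pov}
y(t):=\iint\Phi f(t)\le\|f^0\|_4+\mathcal N(t),\qquad\mathcal N:=N(wf,wf)<\infty .
\end{equation}
Next, $w'+w'_*\le2(w+w_*)$ and $w\ge1$, so that $\int_0^t\|\cT(wf)\|_0\le3\mathcal N(t)$. Also $\|wf\|_0\le\cE$ and $\|wf\|_2\le y$. Therefore \eqref{bil} gives
$$
\mathcal N\le\ka\big(\cE^2+6\cE\mathcal N\big)+2\ka\Lambda\cE\int_0^ty .
$$
We choose $\ka=1/(12\cE)$ and find $\mathcal N\le\cE+\Lambda\int_0^ty$. By \eqref{pov}, Gronwall's lemma and monotone convergence as $n\to\infty$,
\begin{equation}\label{four}
\|f(t)\|_4+N_{2,2}(f,f)(t)\le4\|f^0\|_4\,e^{\Lambda t},\qquad t\le T .
\end{equation}
In particular $[f]_2$ is bounded in terms of $\|f^0\|_4$. The weights $1$, $v$ and $|v|^2$ are now allowed in \eqref{weak}, which gives the conservation laws.

\step{Second step; higher moments.} Suppose in addition that $\theta=0$ for $m+m_*$ large, and that $\|f^0\|_k<\infty$ for an even $k\ge6$. Then $[f]_{k-2}<\infty$, and so $\mathcal N:=N_{k-2,2}(f,f)$ is finite. The inequality
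$$
(m+m_*)^{k/2}-m^{k/2}-m_*^{k/2}\le C_k\big(m^{k/2-1}m_*+m\,m_*^{k/2-1}\big)
$$
gives $\|f(t)\|_k\le\|f^0\|_k+C_k\mathcal N(t)$. We also have $\int_0^t\|\cT f\|_{k-2}\le C_k\mathcal N(t)$. Apply \eqref{bil} to $\jv^{k-2}f$ and $\jv^2f$, with $\ka C_k\cE\le1/2$. After absorption and use of \eqref{four},
$$
\mathcal N(t)\le C\|f^0\|_k+C\int_0^t\big(1+\|\cT f\|_2\big)\|f\|_k\,ds .
$$
The coefficient is integrable in time by the first step. Hence
\begin{equation}\label{high}
[f]_{k-2}+N_{k-2,2}(f,f)(T)\le C\|f^0\|_k,
\end{equation}
where $C$ depends on $f^0$ only through a bound for $\|f^0\|_4$.

\step{Third step; the linearized equation and uniqueness.} Let $k\ge2$ be even. Let $g\ge0$ and $h$ satisfy $[g]_k+[h]_k<\infty$ and $\cT h=Q_\theta(h,g)+S$. We claim that
\begin{equation}\label{lin}
[h]_{k-2}\le C\Big(\|h^0\|_k+\int_0^T\|S\|_k\,dt\Big)=:C\Delta ,
\end{equation}
where $C$ depends only on $k$, $T$, the realization and a bound for $[g]_k$.

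All integrals below are finite by \eqref{crude}. We have
$$
\cT|h|\le Q^+_\theta(|h|,g)-\tfrac12|h|\nu_\theta(g)+\tfrac12g\,\nu_\theta(|h|)+|S| .
$$
For $\phi=\jv^k$ we have $\phi'+\phi'_*+\phi_*-\phi\le C_km^{k/2-1}m_*^{k/2}$. Thus, with $\mathcal N=N_{k-2,k}(h,g)$,
$$
\|h(t)\|_k+\int_0^t\|\cT h\|_{k-2}\,ds\le2\Delta+C_k\mathcal N(t).
$$
Applying \eqref{bil} to $\jv^{k-2}h$ and $\jv^kg$, we get
$$
\mathcal N(t)\le\ka[g]_k\big(3\Delta+C_k\mathcal N(t)\big)+\ka\int_0^t\big(\|\cT g\|_k+2\Lambda[g]_k\big)\|h\|_k\,ds .
$$
We take $\ka C_k[g]_k\le1/2$, and Gronwall's lemma proves \eqref{lin}.

If $f$ and $g$ are integrable solutions, then $[f]_2+[g]_2<\infty$ by the first step, and $\cT(f-g)=Q(f-g,f+g)$. So \eqref{lin} with $k=2$ gives
\begin{equation}\label{lip}
[f-g]_0\le C\|f^0-g^0\|_2 .
\end{equation}
This proves uniqueness and (ii).

\step{Fourth step; existence.} Let $\theta_n=\mathbf 1_{m+m_*\le n}$, and write $Q_n$, $\nu_n$ for the corresponding operators. Put $M=\|f^0\|_0$, take $\Lambda$ from Lemma \ref{lm:occ} with $\ka=1/(16M)$, and let $I\subset[0,T]$ be an interval of length at most $1/(n\Lambda)$. By \eqref{occ},
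$$
\int_I\int\theta_nr|f||g_*|\le\ka\,\big\|\sup\nolimits_I|f^\sharp|\big\|_0\,\big\|\sup\nolimits_I|g^\sharp|\big\|_0 .
$$
Prescribe a nonnegative datum of mass $M$ at the left end of $I$, and let $f_p$ solve $\cT f_p=p$ with this datum. Then $\|\sup_I|f_p^\sharp|\|_0\le M+\|p\|_{L^1}$. It follows that
$$
p\mapsto Q_n^+(|f_p|,|f_p|)-f_p\,\nu_n(|f_p|)
$$
maps the ball of radius $M$ in $L^1(I\times\T^3\times\R^3)$ into itself, with Lipschitz constant at most $8\ka M=1/2$. At the fixed point, $\cT f+\nu_n(|f|)f\ge0$, and $\nu_n(|f|)$ is integrable along a.e.\ characteristic. Hence $f\ge0$. Mass is conserved, so we can iterate, and we obtain a solution $f_n$ of $\cT f_n=Q_n(f_n,f_n)$ on $[0,T]$. It conserves energy, and $N(f_n,f_n)(T)<\infty$ by \eqref{bil}. The first two steps therefore apply to it.

Assume first that $f^0$ has bounded velocity support. For $l>n$,
$$
\cT(f_l-f_n)=Q_n(f_l-f_n,f_l+f_n)+S,\qquad S=(Q_l-Q_n)(f_l,f_l).
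$$
By \eqref{high}, $\int_0^T\|S\|_2\le\frac Cn N_{4,0}(f_l,f_l)\le\frac Cn$. By \eqref{lin}, $(f_n)$ is a Cauchy sequence for the norm $[\,\cdot\,]_0$. In view of \eqref{crude}, $Q_n^\pm(f_n,f_n)$ converges in $L^1$ to $Q^\pm(f,f)$, where $f$ is the limit. So $f$ is an integrable solution.

For general data, the solutions issued from $f^0\mathbf 1_{|v|\le j}$ form a Cauchy sequence for $[\,\cdot\,]_0$ by \eqref{lip}, and we pass to the limit in the same way. The bounds \eqref{four} and \eqref{high} survive both limits by Fatou's lemma, which proves (i). By uniqueness, the solutions built for different $T$ agree.

\step{Fifth step; entropy.} Now let $f_n$ and $\theta$ be the approximate solution and the truncation of Appendix \ref{ap:app}. The first step bounds $[f_n]_2$, and
$$
\cT(f_n-f)=Q_\theta(f_n-f,f_n+f)-Q_{1-\theta}(f,f).
$$
Since $\theta\to1$ locally in measure and $N_{2,2}(f,f)(T)<\infty$, we have $\int_0^T\|Q_{1-\theta}(f,f)\|_2\to0$. By \eqref{lin}, $\sup_{t\le T}\|f_n-f\|_2\to0$. Moreover $\mathcal H(f_n^0)\to\mathcal H(f^0)$ by dominated convergence. Fatou's lemma in the integrated form of \eqref{loch} gives (iii).
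\end{proof}

The convergence in the fifth step does not use $\mathcal H(f^0)<\infty$, and it shows that $f$ is adapted to the noise. The first four steps also hold for $x\in\R^3$, because \eqref{occ} on $\R^3$ follows by periodizing $\varphi$.

\section{Space regularity, regularized noise}\label{sec:reg}

Smooth data develop no singularity in space. For such data, uniqueness extends to all mild solutions, and $f$ is the limit of the solutions driven by regularized paths. This is the meaning of the Stratonovich convention in \cite{LPS}.

\begin{theorem}[Absence of blow-up]\label{th:reg}
In the setting of Theorem \ref{th:wp}, assume that $\|\partial_x^\alpha f^0\|_k<\infty$ for all $\alpha$ and $k$.

(i) For all $\alpha$, $k$ and $T$, $\sup_{t\le T}\|\partial_x^\alpha f(t)\|_k<\infty$. In particular, for $\psi$ of polynomial growth, the average $\rho_\psi=\int\psi f\,dv$ and all its $x$-derivatives are bounded on $[0,T]\times\T^3$.

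(ii) Let $Y_n(t,v)$ be continuous, with $Y_n(0,\cdot)=0$ and $Y_n\to X$ locally uniformly. Let $g_n$ be any mild solution with datum $f^0$ for the characteristics $Y_n$. Then $\sup_{t\le T}\|g_n(t)-f(t)\|_2\to0$ for all $T$. In particular $f$ is the only mild solution of \eqref{eq}.
\end{theorem}

Part (ii) adapts the weak--strong uniqueness argument of Lions \cite{Li}.

\begin{proof}
{\bf First result.} Let $\tau_y$ be translation by $y$ in $x$, and $\delta_y=\tau_y-1$. We show by induction on $l$ that $h=\delta_{y_1}\cdots\delta_{y_l}f$ satisfies $[h]_k\le C_{k,l}|y_1|\cdots|y_l|$ for all even $k$. The case $l=0$ is Theorem \ref{th:wp}(i). For $l\ge1$, the identity $\delta_yQ(f,g)=Q(\delta_yf,\tau_yg)+Q(f,\delta_yg)$ gives
$$
\cT h=Q\big(h,\,f+\tau_{y_1+\dots+y_l}f\big)+S .
$$
Here $S$ is a finite sum of terms $Q(h_1,h_2)$, where $h_1$ and $h_2$ are translates of differences of $f$ along two complementary nonempty sets of the $y_i$. By \eqref{crude} and the induction hypothesis, $\int_0^T\|S\|_{k+2}\le C|y_1|\cdots|y_l|$. The same bound holds for $\|h^0\|_{k+2}$, and \eqref{lin} completes the induction.

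These bounds on differences of all orders give (i). Since $W^{4,1}(\T^3)\subset L^\infty$, we also get
\begin{equation}\label{sup}
\sup_{t\le T}\int\jv^k\sup_x|\partial_x^\alpha f|\,dv<\infty .
\end{equation}

\step{Second result.} We drop the index $n$ and let $\cT_Y$ be the transport operator along $Y$. For a function $F$ put $\tilde F(t,x,v)=F(t,x+X(t,v)-Y(t,v),v)$. Then $\tilde f$ satisfies \eqref{sup} with the same bound, and $\cT_Y\tilde f=Q(\tilde f,\tilde f)+S$ with
$$
S=\widetilde{Q(f,f)}-Q(f,f)+Q(f-\tilde f,f+\tilde f).
$$
By (i), $\sup_{t\le T}\|f-\tilde f\|_3\to0$. By \eqref{sup}, the last term of $S$ has $\|\cdot\|_2$ norm at most $C\|f-\tilde f\|_3$. Continuity of translations in $L^1$ handles the first two terms, and so $\int_0^T\|S\|_2\to0$.

Let $h=\tilde f-g$ and $u=h_+\le\tilde f$. We have $Q^+(g,g)\ge Q^+(\tilde f-u,\tilde f-u)$, and $g\le\tilde f$ where $u>0$. Hence, along a.e.\ characteristic,
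$$
\cT_Yu\le2Q^+(u,\tilde f)-u\,\nu(\tilde f)+\tilde f\,\nu(|h|)+|S| .
$$
By \eqref{sup}, every term on the right is integrable against $m$. Using \eqref{weak},
$$
\|u(t)\|_2\le\int_0^t\Big(2\int r|h|\,\tilde f_*m_*+\|S\|_2\Big)ds\le\int_0^t\big(C\|h\|_2+\|S\|_2\big)ds .
$$
Finally $\|h\|_2=2\|u\|_2+\|g\|_2-\|\tilde f\|_2\le2\|u\|_2$, by the energy inequality for $g$. Gronwall's lemma concludes the proof.
\end{proof}

\section{Brownian noise, solutions without renormalization}\label{sec:bm}

For $H=1/2$, the case studied in \cite{LPS}, the path $Z$ has no local time. However, its variance grows at a rate comparable to $|v-v_*|$, which is the collision kernel. The number of collisions then appears as an It\^o correction.

\begin{theorem}[Brownian Boltzmann equation]\label{th:bm}
Assume \eqref{nd} with $H=1/2$, and let $0\le f^0\le C\jv^{-8}$. For almost every realization, \eqref{eq} has a global integrable solution. It conserves mass, momentum and energy, and for all $T$
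$$
\sup_{t\le T}\|f(t)\|_4+\int_0^T\|Q^\pm(f,f)\|_2\,dt<\infty .
$$
\end{theorem}

This solution is constructed realization by realization. We do not claim that it is unique or adapted.

The proof rests on the following lemma. Its functional plays the role of Bony's one-dimensional interaction functional \cite{Bo,Ce}. A Newtonian potential is used in a similar way for coagulation--diffusion equations in \cite{HR}.

\begin{lemma}[Bilinear Brownian averaging]\label{lm:bm}
Let $p\ge0$ and $\cT p$ be progressively measurable and bounded on $[0,T]$ by a deterministic multiple of $\jv^{-6}$. Assume that $p^0$ is deterministic and that $\int\cT p\,dv\le0$ for a.e.\ $(t,x)$. Then, with $C=C(c_0,C_0)$ and $t\le T$,
$$
\E\,N(p,p)(t)\le C\|p^0\|_0\Big(\sup_x\int p^0dv+\E\int_0^t\|p\|_1\,ds\Big).
$$
\end{lemma}

\begin{proof}
Let $K=2/c_0^2$. Let $\chi\ge0$ be smooth, equal to $1$ on $[0,1/8]$ and to $0$ on $[1/4,\infty)$. Define $G(z)=\int_{|z|}^\infty y^{-2}e^{Ky}\chi(y)\,dy$, and regard it as a function on $\T^3$. Then $0\le G\in W^{1,1}$ and
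$$
\Delta G+K|\nabla G|=-4\pi\delta_0-|z|^{-2}e^{K|z|}\chi'(|z|)\le C-4\pi\delta_0 .
$$
Since $c_0^2r\le\gamma^2\le C_0^2r$, the function $G_\epsilon=G*\Gamma_\epsilon$ satisfies
\begin{equation}\label{gen}
(v-v_*)\cdot\nabla G_\epsilon+\tfrac12\gamma^2\Delta G_\epsilon\le\tfrac12\gamma^2\big(\Delta G_\epsilon+K|\nabla G_\epsilon|\big)\le r\,(C-2\pi c_0^2\,\Gamma_\epsilon).
\end{equation}
Consider
$$
V(t)=\int G_\epsilon(x-y)\,p(t,x,v)\,p(t,y,v_*)=\int G_\epsilon(x-y+Z_t)\,p^\sharp(t,x,v)\,p^\sharp(t,y,v_*),
$$
with integration over $x,y,v,v_*$. We apply It\^o's formula to the last integrand, take expectations and then integrate. The two terms that contain $\cT p$ are nonpositive, because $G_\epsilon(x-y)\ge0$ does not depend on the velocities. By \eqref{gen},
$$
0\le\E V(t)\le V(0)+\E\int_0^t\!\!\int r\big(C-2\pi c_0^2\,\Gamma_\epsilon(x-y)\big)p(s,x,v)\,p(s,y,v_*)\,ds .
$$
We have $V(0)\le\|G\|_{L^1}\|p^0\|_0\sup_x\int p^0dv$, $r\le|v|+|v_*|$ and $\|p(s)\|_0\le\|p^0\|_0$. The result follows as $\epsilon\to0$.
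\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bm}]
Let $f_n$ and $\theta$ be as in Appendix \ref{ap:app}.

\step{First step; a priori bounds.} We drop the index $n$ and set $p=mf+\mathfrak h(f)$. By \eqref{loch}, $p$ satisfies the assumptions of Lemma \ref{lm:bm}. Moreover
$$
mf\le p,\qquad f\log(1+f)\le2p,\qquad p\le2mf+f\log(1+f)+\cM .
$$
Let $\Psi(s)=\int_0^s\log^2(1+y)\,dy\ge\frac18s\log^2(1+s)$, and $y(t)=\|f\|_4+\iint\Psi(f)$. Then $\|p\|_1\le C(1+y)$. We claim that
\begin{equation}\label{yb}
y(t)\le y(0)+CN(p,p)(t).
\end{equation}

For the fourth moment this follows from $m'^2+m_*'^2-m^2-m_*^2\le2mm_*$. For the other term, put $\phi=\log^2(1+f)$. If $f'>f$, then
$$
f(\phi'-\phi)\le2f\,\frac{f'-f}{1+f}\log(1+f')\le2f'\log(1+f'),
$$
and otherwise the left side is nonpositive. The symmetries $\sigma\to-\sigma$ and $(v,v_*,\sigma)\to(v_*,v,-\sigma)$, followed by \eqref{cv}, give
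$$
\int Q_\theta(f,f)\phi\,dv=2\int_{\sigma\cdot(v-v_*)>0}\theta rff_*(\phi'-\phi)\le C\iint rf\log(1+f)\,f_*\,dv\,dv_* .
$$
This proves \eqref{yb}.

Lemma \ref{lm:bm}, \eqref{yb} and Gronwall's lemma now give $\E N(p_n,p_n)(T)\le C_T$, uniformly in $n$. Apply Fatou's lemma to $\sum_{T\in\mathbb N}2^{-T}N(p_n,p_n)(T)/C_T$. For almost every realization there is a subsequence along which, for each $T$, both $N(p_n,p_n)(T)$ and $\sup_{t\le T}\|f_n\|_4$ are bounded.

\step{Second step; weak limits.} Fix such a realization and subsequence, and let $F_n=rf_nf_{n*}$. On $(0,T)\times\T^3\times\R^6$,
$$
\int F_n\big(mm_*+\log(1+f_n)+\log(1+f_{n*})\big)\le C .
$$
So the region where one of $|v|,|v_*|,f_n,f_{n*}$ exceeds $K$ contributes $O(1/\log K)$ to $\int F_n$. Outside that region $F_n$ is bounded and has bounded support. By the Dunford--Pettis theorem and a diagonal extraction, $F_n\rightharpoonup F$ weakly in $L^1$ for every $T$. Since $\theta\to1$ locally in measure, also $\theta F_n\rightharpoonup F$.

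Now $Q_\theta^\pm(f_n,f_n)=\mathcal Q^\pm(\theta F_n)$, where $\mathcal Q^-F=\int F\,dv_*$ and $\mathcal Q^+F=\iint F(v',v'_*)\,d\sigma\,dv_*$ are bounded linear maps between $L^1$ spaces. Hence $q_n=\cT f_n$ converges weakly in $L^1$ to $q=\mathcal Q^+F-\mathcal Q^-F$. For every $t$, $f_n(t)$ then converges weakly to $f(t)$, where $\cT f=q$ and $f(0)=f^0$. It remains to prove that $F=rff_*$.

\step{Third step; compactness of averages.} We use a pathwise form of the computation in \cite{LPS}. For integers $R,T$ and $k\in\mathbb Z^3\setminus\{0\}$, define $U_k:L^2(B_R)\to L^2(0,T)$ by
$$
U_ku(t)=\int_{B_R}e^{-2\pi ik\cdot X(t,v)}u(v)\,dv .
$$
Bounding the norm of $U_k^*U_k$ by its Hilbert--Schmidt norm,
$$
\|U_k\|^4\le\iint_{B_R\times B_R}\Big|\int_0^Te^{2\pi ik\cdot Z_t}dt\Big|^2dv\,dv_* .
$$
Apply Lemma \ref{lm:jn} to the real and imaginary parts, with $\alpha_1=T$ and $\alpha_2=C/(|k|^2r)$. The integrand has $L^2(\Omega)$ norm at most $C/(|k|^2r)$, so $\E\|U_k\|^8\le C|k|^{-4}$. This is summable in $k$. We may therefore assume that, for our realization, $\|U_k\|\to0$ as $|k|\to\infty$, for all $R$ and $T$.

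Let $\psi$ be continuous and supported in $B_R$. If $\cT g=q$, Duhamel's formula and Minkowski's inequality show that the Fourier coefficients of $\int\psi g\,dv$ have $L^2(0,T)$ norm at most
$$
C\|U_k\|\Big(\|\hat g^0(k,\cdot)\|_{L^2(B_R)}+\int_0^T\|\hat q(s,k,\cdot)\|_{L^2(B_R)}\,ds\Big).
$$
The data $f_n^0$ are bounded in $L^2$. By uniform integrability, $q_n$ is the sum of a part bounded in $L^2$ and a part that is uniformly as small as we wish in $L^1$. It follows that $\rho^n_\psi=\int\psi f_n\,dv$ satisfies
$$
\sup_n\|\rho^n_\psi-\Gamma_\epsilon*\rho_\psi^n\|_{L^1((0,T)\times\T^3)}\to0\quad\text{as }\epsilon\to0 .
$$
For fixed $\epsilon$, $\Gamma_\epsilon*\rho^n_\psi$ converges pointwise and boundedly. Therefore $\rho^n_\psi\to\rho_\psi=\int\psi f\,dv$ strongly in $L^1$.

\step{Conclusion.} Let $\psi$ and $\tilde\psi$ be continuous with disjoint compact supports. The product $\rho^n_\psi\rho^n_{\tilde\psi}$ converges in measure to $\rho_\psi\rho_{\tilde\psi}$. It also converges weakly in $L^1$ to $\iint r^{-1}F\psi\tilde\psi_*\,dv\,dv_*$. The two limits coincide, and so $F=rff_*$ a.e. Thus $\cT f=Q(f,f)$. By lower semicontinuity, $\|f(t)\|_4$ is bounded on $[0,T]$ and $N_{2,2}(f,f)(T)<\infty$. The conservation laws follow from \eqref{weak}.
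\end{proof}

\appendix

\section{Approximate equation, entropy inequality}\label{ap:app}

We use the scheme of DiPerna and Lions \cite{DL}, which works for any continuous $X$. We need the change of variables of \cite{ADVW}: for fixed $v_*$ and $\sigma$, on the half-space $\sigma\cdot(v-v_*)>0$,
\begin{equation}\label{cv}
v\mapsto v'\ \text{ is injective},\qquad\Big|\frac{dv'}{dv}\Big|\ge\frac18,\qquad|v-v_*|\le\sqrt2\,|v'-v_*| .
\end{equation}
By symmetry, the same holds for $v_*\mapsto v_*'$ at fixed $v$.

Let $f_n^0=\min(f^0,n)+\cM/n$ and
$$
\theta=\frac{\mathbf 1_{m+m_*\le n}}{1+\frac1n\int|f|\,dv}.
$$
The map $f\mapsto Q^+_\theta(|f|,|f|)-f\nu_\theta(|f|)$ is globally Lipschitz on $L^1$. Picard iteration along the characteristics gives a global adapted solution $f_n$ with datum $f_n^0$ and this right-hand side.

Since $\nu_\theta(|f|)\le C_n$, we have $f_n^\sharp(t)\ge e^{-C_nt}f_n^0>0$. Hence $\cT f_n=Q_\theta(f_n,f_n)$. Restricting $\sigma$ to a half-sphere by symmetry and using \eqref{cv}, we get $Q_\theta^+(|f|,|f|)\le C_n\|f\|_\infty$. The iterates, and therefore $f_n$, are bounded by $e^{C_nt}\|f_n^0\|_\infty$. For $m>n$, $f_n^\sharp$ does not depend on time.

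Mass and energy are conserved, and so $\theta\to1$ locally in measure as $n\to\infty$. Where $m\le n$, $f_n$ is bounded above and below on bounded time intervals, so the chain rule applies. With \eqref{weak} it gives, for $f=f_n$,
\begin{equation}\label{loch}
\int\cT(mf)\,dv=0,\qquad
\int\cT\mathfrak h(f)\,dv=-\frac14\int\theta r(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}\,d\sigma\,dv\,dv_*\le0 .
\end{equation}

\section{Additive functionals, exponential tails}

The next lemma is a form of the John--Nirenberg inequality for processes; see \cite{Le}.

\begin{lemma}\label{lm:jn}
Let $b$ be a bounded, real, progressively measurable process on $[s,t]$. Assume that $\E_\tau\int_\tau^t|b|\le\alpha_1$ and $|\E_\tau\int_\tau^tb|\le\alpha_2$ for all $\tau\in[s,t]$, with constants $\alpha_1,\alpha_2>0$. Then
$$
\PP\Big(\Big|\int_s^tb\Big|\ge6l\sqrt{\alpha_1\alpha_2}\Big)\le2^{-l},\qquad l=1,2,\dots
$$
\end{lemma}

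\begin{proof}
Let $R_\tau=\int_\tau^tb$ and $\alpha=\sqrt{2\alpha_1\alpha_2}$. We have
$$
\E_\tau R_\tau^2=2\,\E_\tau\int_\tau^tb_{\tau'}\,\E_{\tau'}R_{\tau'}\,d\tau'\le\alpha^2 .
$$
So $\E_\tau|R_\tau|\le\alpha$. This extends to stopping times by discrete approximation from above.

Let $S_0=s$, and let $S_{l+1}$ be the first time $\tau\ge S_l$ at which $|\int_{S_l}^\tau b|=4\alpha$, or $t$ if there is none. Let $A_l$ be the event that the first $l$ of these levels are reached. Then
$$
4\alpha\,\PP(A_{l+1})\le\E\big[\mathbf 1_{A_l}(|R_{S_l}|+|R_{S_{l+1}}|)\big]\le2\alpha\,\PP(A_l).
$$
Hence $\PP(A_l)\le2^{-l}$. Outside $A_l$ we have $|\int_s^tb|<4\alpha l\le6l\sqrt{\alpha_1\alpha_2}$.
\end{proof}

\section{Deterministic transport, failure of the bilinear lemma}\label{ap:det}

Suppose that \eqref{bil} holds, with some constants, for a continuous $X$. Take $p=q=0$. Let $f^0$ concentrate at $(0,v)$, and let $g^0$ be $\varphi(x)$ times a bump concentrating at $v_*$, with $\varphi\ge0$ continuous. In the limit,
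$$
r\int_0^T\varphi(Z_t)\,dt\le C\int\varphi ,
$$
where $C$ is locally bounded in $v,v_*$. The inequality then holds for all Borel $\varphi\ge0$.

If $X$ is H\"older continuous in time with an exponent above $1/3$, the range of $Z$ is a null set, and its indicator function gives a contradiction. This covers the deterministic case and every $H>1/3$. If $X$ is locally $\alpha$-H\"older in $v$, uniformly in time, the indicator of a ball of radius $Cr^\alpha$ gives $rT\le Cr^{3\alpha}$ for small $r$, and so $\alpha\le1/3$.

Thus the threshold $1/3$ in Theorem \ref{th:bil} cannot be raised in either variable. This does not imply that \eqref{eq} is ill posed for $H\ge1/3$, and we leave uniqueness in that range open.

\end{document}
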